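\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}

\newtheorem{defi}{Definition}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{ex}{Example}

\begin{document}

\title[Counting theorem]{Counting linear extensions by a randomized jeu de taquin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Novelli, Pak and Stoyanovskii count the standard tableaux of a Ferrers diagram
by sorting arbitrary fillings with jeu de taquin. We show that a randomized
jeu de taquin counts the linear extensions of every poset with $n$ elements,
up to a relative error $\eps$, with $\tilde O(n^2/\eps^2)$ exchanges. The
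running time is $\tilde O(n^{5/2}/\eps^2)$. The exponent was $5$ for the
algorithm of Bubley and Dyer, and becomes $4$ if their sampler is replaced by
the recent one of Wang. If the Hasse diagram has bounded degeneracy, for
instance if it is planar or has bounded degree, the running time is
$\tilde O(n^2/\eps^2)$. For posets given by order queries this last exponent
of $n$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a poset with $n\ge 2$ elements, which we call {\it cells}. A {\it
linear extension} of $P$ is an order-preserving bijection
$P\to\{1,2,\dots,n\}$, and $e(P)$ denotes the number of linear extensions. If
$P$ is a (shifted) skew Ferrers diagram, these are the (shifted) standard skew
tableaux. The words `above' and `below' always refer to the order of the
poset. We shall use real entries, and we allow every cell to have its own
bounds.

\begin{defi}
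A frame is a finite poset $S$ with real numbers $l_p<u_p$, $p\in S$, such that
the open polytope
$$\cQ=\{x\in\mathbb R^S \mid l_p<x_p<u_p \text{ for all } p,\
x_p<x_q \text{ for all } p<q\}$$
is not empty. A filling is a point of $\cQ$ whose entries differ from each
other and from all the bounds.
\end{defi}

The frame $P$ with bounds $0$ and $1$ gives the {\it order polytope} $\cO$. It
is divided into one simplex of volume $1/n!$ for each linear extension, so
that $\vol\cO=e(P)/n!$, see \cite{St}.

\begin{defi}[Slide]
Let $x$ be a filling and $p=p_0$ a cell. The forward path
$p_0<p_1<\dots<p_d$ is obtained by letting $p_{i+1}$ be the cell with the least
entry above $p_i$, as long as this cell exists and its entry is less than
$u_{p_i}$. The backward path $p_0>p_{-1}>\dots>p_{-c}$ is obtained by letting
$p_{i-1}$ be the cell with the greatest entry below $p_i$, as long as this
cell exists and its entry is greater than $l_{p_i}$. The union of the two
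paths is the track of $p$, the number of its cells is its length, and the
interval $(l_{p_{-c}},u_{p_d})$ is its range. For $t$ in the range, the slide
at $p$ with $t$ replaces $x_p$ by $t$ and then exchanges $t$ with its
neighbours on the track until the entries increase along the track.
\end{defi}

Thus a slide is forward jeu de taquin if $t>x_p$, and backward jeu de taquin,
stopped as soon as $t$ is in order, if $t<x_p$.

\begin{ex}
\label{ex1}
Take the skew shape $(3,3,2)/(1)$ with bounds $0$ and $1$. In the filling on
the left the track of the cell $(1,2)$ is $(1,2),(2,2),(3,2)$, and the slide
with $t=.70$ gives the filling on the right.
$$\begin{array}{ccc} & .12 & .47\\ .20 & .35 & .81\\ .56 & .64 & \end{array}
\qquad\qquad
\begin{array}{ccc} & .35 & .47\\ .20 & .64 & .81\\ .56 & .70 & \end{array}$$
Now freeze the cell $(3,2)$ on the left: remove it, and make its entry the
upper bound of all cells below it. The track shrinks to $(1,2),(2,2)$ and its
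range to $(0,.64)$.
\end{ex}

\begin{defi}[Randomized jeu de taquin]
A random slide is the slide at a uniformly chosen cell with a number chosen
uniformly from the range of its track. Randomized jeu de taquin is a sequence
of random slides with independent choices.
\end{defi}

The modified jeu de taquin of Novelli, Pak and Stoyanovskii \cite{NPS} performs
one forward slide for each cell, in a prescribed order. For a Ferrers diagram
and the columnwise order it produces all standard tableaux equally often, and
this is how it counts them. Fischer \cite{F1} found an order with the same
property for shifted diagrams. For other orders the multiplicities satisfy her
symmetry theorem \cite{F2} but need not be equal, and Riegler and Neumann
\cite{RN} exhibit posets for which no order makes them equal. An efficient
exact count for all posets is not to be expected, since computing $e(P)$ is
$\#P$-complete \cite{BW}. We show that jeu de taquin nevertheless counts the
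linear extensions of every poset approximately. For a fixed accuracy and up to
logarithmic factors, it needs no more exchanges than the procedure of
\cite{NPS} needs to sort a single row of $n$ cells.

\section{The counting theorem}

We assume that $P$ is given by queries `is $p<q$?' of unit cost. Operations
with real numbers and the choice of a uniform number in $(0,1)$ also have unit
cost; see the remark on precision in Section~\ref{proofsec}. The symbol
$\tilde O$ hides powers of $\log(n/\eps)$.

Dyer, Frieze and Kannan \cite{DFK} showed that $e(P)$ can be approximated in
polynomial time. Bubley and Dyer \cite{BD} sample an almost uniform linear
extension in time $\tilde O(n^3)$ and approximate $e(P)$ in time
$\tilde O(n^5/\eps^2)$. The bound $\tilde O(n^3(\log e(P))^2/\eps^2)$ of Banks,
Garrabrant, Huber and Perizzolo \cite{BGHP} has the same worst case. The
closest work to ours is that of Wang \cite{W}, who recently proved that the
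promotion chain of \cite{AKS} and the random-to-random shuffle of \cite{AST}
mix in $O(n\log n)$ steps on every poset. This gives a sampler with running
time $\tilde O(n^2)$. The usual reduction from counting to sampling takes
$\tilde O(n^2/\eps^2)$ samples and therefore yields $\tilde O(n^4/\eps^2)$, the
best earlier bound known to us. For comparison, the general volume algorithm
of \cite{CV} tests $\tilde O(n^3/\eps^2)$ points of $\mathbb R^n$ for
membership in a well-rounded body.

Let $\Delta$ be the least positive integer such that every subgraph of the
Hasse diagram of $P$ has a vertex of degree at most $\Delta$ (the {\it
degeneracy}).

\begin{theo}
\label{count}
There is a randomized algorithm which, given a poset $P$ with $n\ge2$ cells and
$0<\eps\le1$, returns a number $Z$ such that $|\log Z-\log e(P)|\le\eps$ with
probability at least $3/4$. With $\lambda=\log(n/\eps)$, the tracks of its
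slides have total length $O(\eps^{-2}n^2\lambda^5)$, and its running time is
$$O\bigl(\eps^{-2}\,n^2\min(\Delta,\sqrt n)\,\lambda^6\bigr).$$
\end{theo}

The algorithm takes one random filling $X$ and freezes its cells in random
order, in blocks of sizes $1,2,4,\dots$. Two estimates balance each other. The
factor by which the volume changes when a block of $k$ cells is frozen can be
measured with $\tilde O(k/\eps^2)$ samples, by narrowing $k$ windows around
their entries simultaneously. On the other hand, about $k$ random cells are
already frozen at this stage. They cut the tracks to length about $n/k$, so
that a sample costs only $\tilde O(n^2/k)$ exchanges. The second estimate
requires the current filling to be independent of the set of frozen cells at
all times, and the windows are designed to ensure this.

Several ingredients are borrowed. Integrating the logarithmic derivative of a
volume is known as path sampling \cite{GM}, and the use of log-concavity to
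bound the variance follows Lov\'asz and Vempala \cite{LV}. Observing a random
point with decreasing noise is the idea behind stochastic localization
\cite{El}, and Lemma~\ref{plant} is a case of what physicists call the
Nishimori identity. The cost analysis is a random sampling argument in the
manner of Clarkson and Shor \cite{CS}.

We use two classical results. {\it Brunn's theorem}: the $d$-th root of the
volume of parallel $d$-dimensional sections of a convex set is concave where
the sections are not empty. {\it Pinsker's inequality}: if $g$ is a
probability density with respect to a probability measure $\pi$ and
$H(g)=\int g\log g\,d\pi$, then $g\pi$ and $\pi$ have total variation distance
at most $\sqrt{H(g)/2}$.

\section{The mixing theorem}

The proof of Theorem~\ref{count} requires that randomized jeu de taquin mixes
quickly in every frame. For the bounds $0$ and $1$ the next theorem is a
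continuous counterpart of the result of \cite{W}, and we claim no novelty in
that case. The proof uses the triangular map of Knothe \cite{Kn}, which was
applied to Gibbs samplers in \cite{ALZ}. Slides with real entries are also
akin to the event chains of \cite{BKW}.

\begin{theo}
\label{mix}
Consider a frame with $m\ge2$ cells, and put
$$w=\min_{p\le q}(u_q-l_p),\qquad \kappa=\max_p(u_p-l_p)/w.$$
Random slides preserve the uniform distribution $\pi$ on $\cQ$. For
$0<\delta<1$ and every initial filling, the distribution after at least
$$\lceil m\log(2m/\delta)\rceil+
\lceil m\log(2m\log(m\kappa)/\delta^2)\rceil$$
random slides is within total variation distance $\delta$ of $\pi$.
\end{theo}

{\it Proof.} We first divide the pairs (filling, cell) into lines. Consider
the slide at $p_0$ with $t>x_{p_0}$, the other case being symmetric, and
disregard the finitely many $t$ that are entries or bounds. Let $t$ come to
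rest in $p_i$ and call the result $x'$. Then $x'_{p_j}=x_{p_{j+1}}$ for
$0\le j<i$. No entry decreases. Every new entry is less than the upper bound
of its cell and at most every old entry above that cell. Hence $x'$ is a
filling. For $0\le j<i$ the cell $p_j$ now holds the old entry of $p_{j+1}$,
which exceeds $l_{p_{j+1}}$ and all other entries below $p_{j+1}$. Nothing has
changed above $p_i$ or below $p_0$. Therefore $(x',p_i)$ has the same track as
$(x,p_0)$.

It follows that slides define an equivalence relation on pairs. Each class is
a {\it line} $(x(t),p(t))$, where $t$ runs through the range
$(\alpha,\beta)$, the cell $p(t)$ contains $t$, and the set of the other
$m-1$ entries is fixed. Once this set is prescribed there are finitely many
lines, and Lebesgue measure induces the measure $dt$ on each of them. In this
proof let $\E$ refer to a pair $(x,p)$ in which $x$ and $p$ are uniform and
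independent. By Fubini's theorem, the average $\bar\phi$ of a function $\phi$
over lines is its conditional expectation given the line. A random slide thus
turns a density $g$ with respect to $\pi$ into
$$g'(x)=\frac1m\sum_p\bar g(x,p).$$
In particular it preserves $\pi$.

\medskip

We claim that every bounded Borel density $g$ satisfies
\begin{equation}
\label{entropy}
H(g')\le(1-1/m)\,H(g).
\end{equation}
Replacing $g$ by $(1-c)g+c$ and letting $c\to0$, we may assume that $g$ is
bounded away from zero. Number the cells $1,\dots,m$ along a linear extension.
Let $\nu_p(\,\cdot\mid x_1,\dots,x_{p-1})$ and
$\pi_p(\,\cdot\mid x_1,\dots,x_{p-1})$ be the conditional densities of the
$p$-th entry under $g\pi$ and $\pi$. Both are positive precisely on the open
interval of those $x_p$ for which $(x_1,\dots,x_p)$ extends to a point of
$\cQ$, and $\pi_p$ is continuous there by Brunn's theorem. Define
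$T_p=T_p(x_1,\dots,x_p)$ recursively by
$$\int_{-\infty}^{T_p}\pi_p(s\mid T_1,\dots,T_{p-1})\,ds=
\int_{-\infty}^{x_p}\nu_p(s\mid x_1,\dots,x_{p-1})\,ds.$$
Then $T=(T_1,\dots,T_m)$ maps $\cQ$ into $\cQ$. As a function of $x_p$, the
coordinate $T_p$ is increasing, and its derivative is almost everywhere
$$D(x,p)=\frac{\nu_p(x_p\mid x_1,\dots,x_{p-1})}
{\pi_p(T_p\mid T_1,\dots,T_{p-1})}.$$
Multiplying these quotients gives $\prod_pD(x,p)=g(x)$.

The function $t\mapsto T_{p(t)}(x(t))$ increases along every line. This is
clear while $p(t)$ is constant. Let $p(t)=p$ and $p(t')=q$, where $p<q$ are
consecutive cells of the track. Then $x(t)$ and $x(t')$ differ only in $p$ and
$q$, and $x(t)_p<x(t')_p$. As $T_p$ does not depend on $x_q$ and $T$ takes
values in $\cQ$, we have
$$T_p(x(t))\le T_p(x(t'))<T_q(x(t')).$$
The function exceeds $\alpha$ while $p(t)$ is the lowest cell of the track,
and it is less than $\beta$ while $p(t)$ is the highest. So the integral of
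its derivative is at most $\beta-\alpha$, that is, $\bar D\le1$. From
$\log y\le y-1$ we obtain
$$\E\bigl[g\log(D\bar g/g)\bigr]\le\E[D\bar g]-1=\E[\bar D\bar g]-1\le0.$$
Here $\log D$ is integrable, because $\E D\le1$ and $\sum_p\log D(x,p)$ is
bounded. Moreover $\E[g\log D]=H(g)/m$, and
$\E[g\log\bar g]=\E[\bar g\log\bar g]\ge H(g')$ by convexity. This proves
(\ref{entropy}).

\medskip

Finally we deal with the initial filling. Mark its entries by $1,\dots,m$. Let
marks move with the entries, and let a new entry inherit the mark of the one
it replaces. Choosing a uniform cell is the same as choosing a uniform mark,
so the sequence of marks can be drawn in advance. With probability at least
$1-\delta/2$ all marks occur among its first $\lceil m\log(2m/\delta)\rceil$
terms. Condition on such an initial sequence. List the $m$ entries present
after these slides in the order of their creation. Each has conditional
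density at most $1/w$ given the earlier ones, since every range has length at
least $w$. The filling is one of the $m!$ arrangements of this list, so it has
a density $g\le m!\,w^{-m}\vol\cQ\le(m\kappa)^m$ with respect to $\pi$. Thus
$H(g)\le m\log(m\kappa)$. By (\ref{entropy}) the remaining slides reduce $H$
to at most $\delta^2/2$, and Pinsker's inequality completes the proof. \qed

\section{Proof of the counting theorem}
\label{proofsec}

The {\it data} are three independent random objects: a uniform point $X$ of
$\cO$, a uniform ordering $\sigma$ of the set $P$, and independent numbers
$\theta_p$, $p\in P$, with density
$$\psi(v)=30\,v^2(1-v)^2,\qquad 0<v<1.$$
(This is the density of the median of five uniform numbers.) Put
$J=\lfloor\log_2n\rfloor+1$ and $k_j=2^{j-1}$. For $1\le j\le J$ let $F_j$
consist of the first $k_j-1$ cells in $\sigma$, and let $F_{J+1}=P$. The
$j$-th {\it block} is $B_j=F_{j+1}\setminus F_j$, so that $|B_j|\le k_j$.

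We freeze the cells of $F_j$ as in Example~\ref{ex1}. This gives the frame
$P\setminus F_j$ with bounds
$$l_p=\max(\{0\}\cup\{X_f\mid f\in F_j,\ f<p\}),\quad
u_p=\min(\{1\}\cup\{X_f\mid f\in F_j,\ f>p\}).$$
Its polytope $\cO_j$ is the section of $\cO$ on which the entries in $F_j$ are
those of $X$. Put $W_j=\vol\cO_j$ and $W_{J+1}=1$. Then $W_1=e(P)/n!$.

\begin{defi}[Windows]
For $r>0$ and $s\in B_j$ put $a_s=X_s-r\theta_s$ and $b_s=a_s+r$. In the frame
$P\setminus F_j$, attach to every $s\in B_j$ four pendant cells with bounds
$a_s$ and $b_s$: two maximal cells that cover only $s$, and two minimal cells
that are covered only by $s$. We denote the polytope of the new frame by
$\cQ_j(r)$ and its volume by $V_j(r)$.
\end{defi}

The number $m_j\le5n$ of cells in this frame is not random. Integration over
the pendant entries gives, with $y_+=\max(y,0)$,
\begin{equation}
\label{V}
V_j(r)=\int_{\cO_j}\ \prod_{s\in B_j}(x_s-a_s)_+^2\,(b_s-x_s)_+^2\,dx.
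\end{equation}
Let $X^+\in\cQ_j(r)$ agree with $X$ on $P\setminus F_j$, with independent
pendant entries that are uniform in $(a_s,X_s)$ and $(X_s,b_s)$ respectively.
Almost surely $X^+$ is a filling. For $Y\in\cQ_j(r)$ let $\widehat Y\in\cO$ be
obtained by deleting the pendant entries and restoring the frozen ones.

\begin{lem}
\label{plant}
Fix $j$ and $r$. Given the data, let $Y$ be either a uniform point of
$\cQ_j(r)$ or the result of a fixed number of random slides applied to $X^+$.
Then $\widehat Y$ is uniform on $\cO$ and independent of $\sigma$. Given
$\sigma$, each of the numbers $(Y_s-a_s)/r$, $s\in B_j$, has density $\psi$.
\end{lem}

{\it Proof.} The frame is determined by
$\cI=(\sigma,(X_f)_{f\in F_j},(a_s)_{s\in B_j})$. Given $\sigma$, the joint
density of $X\in\cO$ and $(a_s)$ is proportional to
$\prod_s(X_s-a_s)_+^2(b_s-X_s)_+^2$. The conditional density of the pendant
entries is the reciprocal of this product. Hence $X^+$ is uniform on
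$\cQ_j(r)$ given $\cI$. So is $Y$, in the second case by Theorem~\ref{mix}.
Therefore $(\cI,Y)$ has the same distribution as $(\cI,X^+)$, and for $X^+$
the assertions hold by definition. \qed

\medskip

The two extreme sizes of the windows recover $W_j$ and $W_{j+1}$. Put
$$\eta=\frac1{100n^2},\qquad R=\frac{10^4n^4}{\eps}.$$
Call the data {\it separated} if any two of the numbers $0$, $1$, $X_p$ differ
by more than $\eta$ and all $\theta_p$ lie in $[\eta,1-\eta]$. The sorted
entries of $X$ are distributed as $n$ sorted independent uniform numbers.
Hence separation fails with probability at most
$n(n+1)\eta+20n\eta^3<0.02$.

\begin{lem}
\label{ends}
If the data are separated, then $\log e(P)$ differs by at most $\eps/10$ from
$$\log n!-9n\log R-\sum_{p\in P}\log\psi(\theta_p)+
\sum_{j=1}^J\log\frac{V_j(R)}{V_j(1/R)}.$$
\end{lem}

{\it Proof.} Put $\zeta=1/(R\eta)=\eps/(100n^2)$. For $r=R$ and $x\in\cO_j$,
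the numbers $x_s-a_s$ and $b_s-x_s$ equal $R\theta_s$ and $R(1-\theta_s)$ up
to a relative error $\zeta$. By (\ref{V}),
$$\Bigl|\log V_j(R)-\log W_j-
\sum_{s\in B_j}\log\bigl(R^4\psi(\theta_s)/30\bigr)\Bigr|\le8|B_j|\zeta.$$

Next let $f(z)$ be the volume of the section of $\cO_j$ on which the entries
in $B_j$ are given by $z$; for $j=J$ a non-empty section has volume $1$. For
$z_0=(X_s)_{s\in B_j}$ we have $f(z_0)=W_{j+1}$. By separation the sections
are not empty on the cube $\|z-z_0\|_\infty\le\eta/2$, and by Brunn's theorem
$f^{1/n}$ is concave there. If $\|z-z_0\|_\infty\le1/R$, then
$z=(1-2\zeta)z_0+2\zeta z'$ with $z'$ in the cube, whence
$f(z)^{1/n}\ge(1-2\zeta)f(z_0)^{1/n}$. The same holds for $2z_0-z$, so
concavity also gives $f(z)^{1/n}\le(1+2\zeta)f(z_0)^{1/n}$. Since
$\int_0^ry^2(r-y)^2dy=r^5/30$, it follows from (\ref{V}) that
$$\bigl|\log V_j(1/R)-\log W_{j+1}-|B_j|\log(R^{-5}/30)\bigr|\le4n\zeta.$$
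Subtract the two estimates and sum over $j$. The terms
$\log W_j-\log W_{j+1}$ add up to $\log(e(P)/n!)$, and the total error is at
most $8n\zeta+4nJ\zeta\le8n^2\zeta<\eps/10$. \qed

\medskip

To pass from $1/R$ to $R$ we estimate $\mu_j(r)=rV_j'(r)/V_j(r)$ by means of
the positive function
$$h_{j,r}(x)=2r\sum_{s\in B_j}
\Bigl(\frac{\theta_s}{x_s-a_s}+\frac{1-\theta_s}{b_s-x_s}\Bigr),
\qquad x\in\cQ_j(r).$$

\begin{lem}
\label{var}
The function $\log V_j$ is concave. If $Y$ is uniform on $\cQ_j(r)$ given the
data, then $\E[h_{j,r}(Y)\mid\text{data}]=\mu_j(r)$, and
$$\E\,\mu_j(r)\le10k_j,\qquad
\E\Var\bigl(h_{j,r}(Y)\mid\text{data}\bigr)\le40k_j.$$
\end{lem}

{\it Proof.} The bounds $a_s$ and $b_s$ are affine in $r$. So
$\{(r,x)\mid r>0,\ x\in\cQ_j(r)\}$ is convex, and the first assertion follows
from Brunn's theorem. Let $\Phi$ be the integrand in (\ref{V}), and write
$h=h_{j,r}$. Where $\Phi>0$, its derivatives with respect to $r$ satisfy
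$r\Phi'=h\Phi$ and $r^2\Phi''=(h^2-h^*)\Phi$, with
$$h^*(x)=2r^2\sum_{s\in B_j}
\Bigl(\frac{\theta_s^2}{(x_s-a_s)^2}+\frac{(1-\theta_s)^2}{(b_s-x_s)^2}\Bigr).$$
The derivative $\Phi'$ is locally Lipschitz in $r$, uniformly in $x$, and at
each given $r$ it is differentiable for almost all $x$. We may therefore
differentiate twice under the integral sign:
$$\frac{rV_j'}{V_j}=\E[h(Y)\mid\text{data}],\qquad
\frac{r^2V_j''}{V_j}=\E[h(Y)^2-h^*(Y)\mid\text{data}].$$
The inequality $V_jV_j''\le(V_j')^2$ now says that the conditional variance of
$h(Y)$ is at most the conditional mean of $h^*(Y)$. We bound the numerators in
$h$ and $h^*$ by $1$ and apply Lemma~\ref{plant}. As $\psi$ is symmetric about
$1/2$, with $\int\psi(v)v^{-1}dv=5/2$ and $\int\psi(v)v^{-2}dv=10$, we obtain
$\E h(Y)\le10|B_j|$ and $\E h^*(Y)\le40|B_j|$. \qed

\medskip

{\it Proof of Theorem~\ref{count}.} Put
$$L=2\log R,\quad N_j=\lceil10^4JL^2k_j/\eps^2\rceil,\quad
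\gamma_j=L/N_j,\quad r_{j,i}=\exp(i\gamma_j)/R.$$
Then $L=O(\lambda)$, $r_{j,0}=1/R$ and $r_{j,N_j}=R$. With a sufficiently
large absolute constant $C$, the algorithm is the following.
\begin{enumerate}
\item[1.] Obtain $X$ from any filling of $\cO$ by $\lceil Cn\lambda\rceil$
random slides. Draw $\sigma$ and the numbers $\theta_p$.
\item[2.] For $1\le j\le J$ and $0\le i<N_j$, obtain $Y_{j,i}$ from
$X^+\in\cQ_j(r_{j,i})$ by $\lceil Cm_j\lambda\rceil$ random slides. Each of
these {\it runs} uses new pendant entries and new random choices.
\item[3.] Return the number $Z$ with
$$\log Z=\log n!-9n\log R-\sum_{p\in P}\log\psi(\theta_p)+
\sum_{j=1}^J\gamma_j\sum_{i=0}^{N_j-1}h_{j,r_{j,i}}(Y_{j,i}).$$
\end{enumerate}
By Theorem~\ref{mix} with $\kappa=1$, the distribution of $X$ is within $0.01$
of the uniform one. We add $0.01$ to the probability of failure and assume
from now on that $X$ is uniform.

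\medskip

{\it Accuracy.} Suppose that the data are separated and $1/R\le r\le R$. Let
$z$ be the point in the closure of $\cQ_j(r)$ that agrees with $X$ and has the
entry $X_s$ in the cells pendant at $s$. For $p\le q$ we have
$u_q-l_p\ge u_q-z_q\ge\eta/R$. Hence $\kappa\le R^2/\eta$. Apply
Theorem~\ref{mix} with $\delta=1/(100\sum_jN_j)$, for which
$\log(1/\delta)=O(\lambda)$. At the price of another $0.01$, and of $0.02$ for
separation, we may assume in this part of the proof that the $Y_{j,i}$ are
uniform and independent given the data.

Let $A=\sum_j\gamma_j\sum_{i<N_j}\mu_j(r_{j,i})$, and note that
$\sum_jk_j\gamma_jL\le10^{-4}\eps^2$. By Lemma~\ref{var}, the difference
between $A$ and the double sum in Step~3 has second moment at most
$$\sum_j\gamma_j^2N_j\cdot40k_j\le0.004\,\eps^2.$$
Its absolute value exceeds $\eps/2$ with probability at most $0.016$.

Now fix $j$ and drop it from the notation. Since $\log V$ is concave,
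$$(1-e^{-\gamma})\,\mu(r_{i+1})\le\log\frac{V(r_{i+1})}{V(r_i)}\le
(e^\gamma-1)\,\mu(r_i).$$
As $\gamma\le1$, the two coefficients lie between $\gamma-\gamma^2$ and
$\gamma+\gamma^2$. Summing over $i$ and using $\mu\ge0$ we get
$$\Bigl|\log\frac{V(R)}{V(1/R)}-\gamma\sum_{i<N}\mu(r_i)\Bigr|\le
\gamma\mu(r_0)+\gamma^2\sum_{i<N}\mu(r_i).$$
By Lemma~\ref{var} the right-hand side has mean at most
$10k\gamma(1+L)\le20k\gamma L$. By Markov's inequality, $A$ differs from
$\sum_j\log(V_j(R)/V_j(1/R))$ by more than $\eps/4$ with probability at most
$0.008$. Together with Lemma~\ref{ends}, this shows that
$|\log Z-\log e(P)|\le\eps$ except with probability at most $0.064$.

\medskip

{\it The length of the tracks.} Let $Y$ be the filling before any given slide
of a run for the $j$-th block. By Lemma~\ref{plant}, given $\widehat Y$ the
set $F_j$ is a uniform subset of $P$ with $k_j-1$ elements. In a list of all
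$n$ cells, the expected number of cells that precede the first member of such
a subset is $(n-k_j+1)/k_j$. This implies the following.
\begin{enumerate}
\item[$(*)$] In any sequence of distinct cells that is determined by
$\widehat Y$, the longest initial segment avoiding $F_j$ has expected length
at most $n/k_j$.
\end{enumerate}
Let $p\in P\setminus F_j$. If the forward path of $p$ in $Y$ enters a pendant
cell, it ends there. If it passes from $q$ to $q'\in P\setminus F_j$, then
$Y_{q'}<u_q$, so $q'$ also has the least entry above $q$ in $\widehat Y$. Thus,
apart from at most one pendant cell, the path is an initial segment of the
forward path of $p$ in $\widehat Y$, and it avoids $F_j$. The same holds for
backward paths. The track of a cell pendant at $s$ consists of that cell and a
part of the track of $s$. By $(*)$, the lengths of the tracks of all $m_j$
cells have an expected sum of at most $5n(3+2n/k_j)\le25n^2/k_j$.

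A run consists of $O(m_j\lambda)$ slides at uniformly chosen cells, so its
tracks have expected total length $O(n^2\lambda/k_j)$. For all runs together
we obtain
\begin{equation}
\label{tracks}
\sum_{j=1}^JN_j\cdot O(n^2\lambda/k_j)=O(\eps^{-2}n^2\lambda^5).
\end{equation}
Step~1 contributes only $O(n^2\lambda)$.

\medskip

{\it The running time for small $\Delta$.} Sorting the cells by the number of
cells below them gives a linear extension in time $O(n^2)$. To find the cells
that cover $p$, go through the cells above $p$ in this order and keep those
that are not above a cell already kept. Finding $c$ edges of the Hasse diagram
in this way takes time $O(n^2+nc)$, and $c\le\Delta n$. We stop if $c$ exceeds
$n^{3/2}$, for then $\Delta>\sqrt n$. Otherwise, repeated deletion of a vertex
of least degree determines $\Delta$ and orients the edges so that at most
$\Delta$ of them leave each cell.

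Suppose that $\Delta\le\sqrt n$. Every cell keeps two balanced search trees,
which contain the entries in $\widehat Y$ of its upper and of its lower
neighbours along incoming edges. The next cell of a path is found by
inspecting one tree, the outgoing edges and the pendant cells. The change of an
entry affects at most $\Delta$ trees. Each cell of a track therefore costs
$O(\Delta\log n)$. Each of the $\sum_jN_j=O(\eps^{-2}n\lambda^3)$ runs is set
up and evaluated in time $O(n\Delta\log n)$. By (\ref{tracks}) the expected
time is $O(\eps^{-2}n^2\Delta\lambda^6)$.

\medskip

{\it The running time for $\Delta>\sqrt n$.} Here the frozen cells also shorten
the search for the next cell. We describe this for forward paths and keep a
second, symmetric structure for backward paths. For $q\in P\setminus F_j$ put
$$K(q)=\{p\in P\setminus F_j\mid p<q,\ Y_q<u_p\}.$$
A forward path can pass from $p\in P\setminus F_j$ to $q$ only if $p\in K(q)$.
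Call $q$ {\it heavy} if $|K(q)|>\sqrt n$, and {\it light} otherwise. If the
cells above a fixed $p$ are listed by increasing entry in $\widehat Y$, then
those $q$ with $p\in K(q)$ precede all members of $F_j$. By $(*)$ we have
$\E\sum_q|K(q)|\le n^2/k_j$. So the expected number of heavy cells before any
given slide is at most $n^{3/2}/k_j$.

Once for each $j$, we sort the cells $p$ below each $q$ by decreasing $u_p$,
in time $O(n^2\log n)$. The set $K(q)$ is always an initial segment of this
list and is located by binary search. Every $p$ keeps a search tree of the
light cells $q$ with $p\in K(q)$, and one further tree holds the heavy cells.
All trees are ordered by entries. When the entry of a cell changes, we delete
the cell from at most $\sqrt n$ trees and insert it into at most $\sqrt n$
trees. Setting up and evaluating a run takes time $O(n^{3/2}\log n)$.

To continue a path from $p\in P\setminus F_j$, let $y$ be the minimum of
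$u_p$, the entries in the tree of $p$, and the entries of the upper pendant
cells of $p$, if any. Go through the heavy cells with entries in $(Y_p,y)$ in
increasing order until one of them is above $p$. If there is one, it is the
next cell. If not, the next cell is the one containing $y$, or the path ends
if $y=u_p$. Since the entries increase along the path, each heavy cell is
examined at most once for the whole path. A slide with a track of length
$\ell$, in the presence of $b$ heavy cells in the two structures, therefore
costs $O((\ell\sqrt n+b)\log n)$. The expected time for a run is
$O(n^{5/2}\lambda^2/k_j)$, and summation as in (\ref{tracks}) gives
$O(\eps^{-2}n^{5/2}\lambda^6)$. For Step~1 the trivial bounds $\ell\le n$ and
$b\le2n$ suffice.

\medskip

We interrupt the algorithm as soon as the total length of the tracks or the
running time exceeds twenty times our bound for its expectation. This adds at
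most $0.1$ to the probability of failure, which remains below $1/4$. \qed

\medskip

{\it Remark on precision.} Slides only move and compare entries, and each new
entry is computed from two bounds and one uniform number, so rounding errors
do not accumulate. For separated data, a new entry falls within $\xi$ of
another entry or of a bound with probability $O(n\xi R/\eta)$. Hence numbers
with $O(\lambda)$ binary digits suffice, and the bounds hold for bit
operations up to further powers of $\lambda$.

\medskip

For arbitrary posets we do not know whether the exponent $5/2$ can be lowered
to $2$. For bounded $\Delta$, which includes planar Hasse diagrams, posets of
bounded width and skew diagrams of any fixed dimension, the exponent is $2$.

\begin{cor}
Fix $d\ge1$ and $0<\eps\le1/3$. For the class of posets with $\Delta\le d$,
given by order queries, the time needed to approximate $\log e(P)$ within
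$\eps$ with probability $3/4$ is $O(n^2\log^6n)$ and $\Omega(n^2)$.
\end{cor}

{\it Proof.} The upper bound is Theorem~\ref{count}. For the lower bound,
compare the antichain with the poset that has a single relation, on a
uniformly chosen pair of cells. They have $n!$ and $n!/2$ linear extensions,
and $2\eps<\log2$. The distributions of the output must therefore have total
variation distance at least $1/2$. The two computations agree until the chosen
pair is queried. On the antichain the algorithm must thus query at least
$\frac12\binom n2$ pairs on average. \qed

\end{document}
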